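\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\sym}{\operatorname{sym}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bs}{\backslash}\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}\newcommand{\cR}{\mathcal R}\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}\newcommand{\cM}{\mathcal M}\newcommand{\fa}{\mathfrak a}
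\newcommand{\sU}{\mathsf U}\newcommand{\sV}{\mathsf V}
\newcommand{\sX}{\mathsf X}\newcommand{\sY}{\mathsf Y}
\newcommand{\bl}{{\boldsymbol\lambda}}\newcommand{\br}{\mathbf r}\newcommand{\bc}{\mathbf c}

\begin{document}

\title[Symmetry types of $\GL(n)$ families]{A partially unfolded $\GL(n)$ Kuznetsov formula and low-lying zeros with Fourier support $n-1/n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Under the generalized Riemann hypothesis, we determine the one-level density of the standard $L$-functions of Hecke--Maass cusp forms for $\GL(n,\Z)$, $n\ge3$, for test functions with Fourier support in $(-n+1/n,\,n-1/n)$. For $n=3$ this replaces the bound $4/15$ of Goldfeld and Kontorovich by $8/3$. Neither the Ramanujan conjecture nor harmonic weights are needed, and the forms may be confined to spectral windows of width $T^{1/2+\eps}$. For the symmetric square and adjoint families on $\GL(3)$ we replace $2/27$ by $5/8$ and $4/9$.
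\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Symmetry Types}
The density conjecture of Katz and Sarnak \cite{KS} predicts that the zeros near the central point, in a natural family of $L$-functions, behave like the eigenvalues near $1$ in a large classical compact group. It is known only for test functions whose Fourier transform has restricted support, and the radius of that support measures the strength of a result. For $\GL(2)$ newforms, Iwaniec, Luo and Sarnak \cite{ILS} reached radius $2$ under GRH. Larger $\GL(2)$ families allow $4$ \cite{BCL} and $8/3$ \cite{Pa}.

Much less has been known in higher rank. Assuming GRH and the Ramanujan conjecture, Goldfeld and Kontorovich \cite{GK} treated the standard, symmetric square and adjoint $L$-functions of $\GL(3)$ Maass forms, with radii $4/15$, $2/27$ and $2/27$. Sharper orthogonality relations on $\GL(3)$ are proved in \cite{Bl,BBR,BZ}. For general $n$, Matz and Templier \cite{MT} obtained a small radius without harmonic weights, and Jana \cite{Ja} obtained a radius of at most $1$ for the family ordered by analytic conductor. These works estimate the contribution of each prime separately. We know of no earlier result with radius greater than $1$ for Maass forms of level one when $n\ge3$.

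We obtain the following radii:
\begin{enumerate}
\item $n-1/n$ for the standard $L$-functions on $\GL(n)$, for every $n\ge3$;
\item $5/8$ for the symmetric square $L$-functions on $\GL(3)$;
\item $4/9$ for the adjoint $L$-functions on $\GL(3)$.
\end{enumerate}

We never write down a Kloosterman sum. Instead we unfold the geometric side of the Kuznetsov formula only partially. It then becomes a sum of inner products of automorphic functions on the groups $\GL(m)$, $m<n$, of varying level. A Hecke operator on $\GL(n)$ turns into the corresponding operator on $\GL(m)$, where GRH gives square-root cancellation over the primes. The rest is estimated by the Cauchy--Schwarz inequality.

A second spectral expansion, followed by GRH for the forms that occur in it, was used on $\GL(2)$ by Baluyot, Chandee and Li \cite{BCL}. Buttcane \cite[\S5]{Bu} suggested treating unbalanced $\GL(3)$ Kloosterman sums by $\GL(2)$ methods. Our test functions are wave packets in the spirit of Nelson and Venkatesh \cite{NV}, indexed by Jacobi matrices as in Kostant's work on the Toda lattice \cite{Ko}. We average them by means of Stade's formula, as Blomer does in \cite{Bl}. Lemma \ref{lem:root} is an $L^2$ form of the root exchange of \cite{JPSS,GRS}.

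\subsection{Hecke--Maass forms}
Fix $n\ge3$, and let $\phi$ run over the Hecke--Maass cusp forms on $\GL_n(\Z)\bs\GL_n(\R)/O(n)\R^\times$. Write
\[
L_\infty(s,\phi)=\prod_{j=1}^n\Gamma_\R(s+\mu_j),\qquad
-\frac{L'}{L}(s,\phi)=\sum_\ell\frac{\Lambda(\ell)a_\phi(\ell)}{\ell^s},\qquad
\cL_\phi=\operatorname*{Res}_{s=1}L(s,\phi\times\tilde\phi).
\]
Let $\xi_\phi$ be the vector $\operatorname{Im}\mu$, arranged in decreasing order. It lies in the positive chamber of $\fa=\{x\in\R^n:\sum x_j=0\}$.

Fix a rapidly decreasing Lipschitz function $h\ge0$ on $\fa$, not identically zero on the chamber. Put $h_T(\xi)=h((\xi-Tx_0)/M)$, where we allow two choices.
\begin{itemize}
\item \emph{Long window:} $x_0=0$ and $M=T$.
\item \emph{Short window:} $M=T^\beta$ with $1/2<\beta<1$, and $x_0$ is a point of the chamber with $\cD(x_0)\ne0$. Here $\cD$ is the nonzero polynomial of \S\ref{ss:reg}.
\end{itemize}
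For $\iota=1$ (harmonic weights) or $\iota=0$ (natural weights), define
\[
\E\,f(\phi)=\sum_\phi f(\phi)\frac{h_T(\xi_\phi)}{\cL_\phi^{\iota}}\Big/\sum_\phi\frac{h_T(\xi_\phi)}{\cL_\phi^{\iota}} .
\]
By \emph{GRH} we mean the Riemann hypothesis for all $L(s,\tau\times\tau')$, where $\tau,\tau'$ are unitary cuspidal representations of general linear groups over $\Q$ of degree at most $n$. This includes the standard $L$-functions.

\subsection{Orthogonality on average over primes}
\begin{theorem}\label{thm:primes}
Assume GRH. Let $\delta>0$, and let $V$ be a real smooth function supported in $[1/2,2]$. There is $c>0$ such that
\[
\E\sum_\ell\frac{\Lambda(\ell)a_\phi(\ell)}{\sqrt\ell}\,V\Big(\frac\ell Y\Big)\ll T^{-c}
\qquad\text{for } T^{1/2}\le Y\le T^{n^2-1-\delta}.
\]
The bound is uniform for $V$ in a bounded subset of $C_c^\infty([1/2,2])$.
\end{theorem}

\subsection{Low-Lying Zeros}
Let $\rho(\phi)$ be $\phi$ or, when $n=3$, one of $\sym^2\phi$ and $\Ad\phi$. Put $C_\rho=T^n$ in the first case and $C_\rho=T^6$ in the other two. For an even Schwartz function $\psi$, let
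\[
D(\rho(\phi);\psi)=\sum_\gamma\psi\Big(\gamma\frac{\log C_\rho}{2\pi}\Big),
\]
where $1/2+i\gamma$ runs over the nontrivial zeros of $L(s,\rho(\phi))$ with multiplicity.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and assume GRH. If $\hat\psi$ is supported in $(-n+1/n,\,n-1/n)$, then for either window and either weight,
\[
\E\,D(\phi;\psi)=\int_\R\psi(x)\,dx+O\Big(\frac1{\log T}\Big).
\]
\end{theorem}

\begin{theorem}\label{thm:gl3}
Let $n=3$ and $\iota=1$. Assume GRH, and the Ramanujan conjecture for $\GL(2)$ and $\GL(3)$. Then
\begin{align*}
\E\,D(\sym^2\phi;\psi)&=\int_\R\psi(x)\,dx+O\Big(\frac1{\log T}\Big)
&&\text{if }\operatorname{supp}\hat\psi\subset(-\tfrac58,\tfrac58),\\
\E\,D(\Ad\phi;\psi)&=\int_\R\psi(x)\Big(1-\frac{\sin2\pi x}{2\pi x}\Big)dx+O\Big(\frac1{\log T}\Big)
&&\text{if }\operatorname{supp}\hat\psi\subset(-\tfrac49,\tfrac49).
\end{align*}
\end{theorem}

Letting $\psi\ge0$ approach a Fej\'er kernel in Theorem \ref{thm:main} gives the following.

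\begin{cor}
Under GRH, the proportion (with respect to $\E$) of forms with $L(1/2,\phi)\ne0$ is at least $1-n/(n^2-1)-o(1)$. For $n=3$ this is $5/8-o(1)$.
\end{cor}

\begin{rmk}
The weight $h_{T,R}$ of \cite{GK} is covered. By Stirling's formula, on the regular forms of \S\ref{ss:reg} it is $1+O(T^{-1/2})$ times a fixed multiple of $T^{3R}h(\xi/T)$, where $h(x)=e^{-|x|^2}\prod_{i<j}|x_i-x_j|^R$. The remaining forms are discarded as in \S\ref{sec:avg}. Multiplying $C_\rho$ by a constant does not affect the proofs. We do assume GRH for more $L$-functions than \cite{GK} does.
\end{rmk}

\begin{rmk}
The results of \cite{ILS} for newforms of given level, and of \cite{HR} for Dirichlet characters, stop when the primes reach the square of the size of the family. A window of width $M$ contains about $T^{n(n-1)/2}M^{n-1}$ forms. As $\beta\to1/2$, the square of this number becomes $T^{n^2-1}$. So Theorem \ref{thm:main} reaches the same threshold for the shortest windows. For the long window the threshold would be the radius $n+1-2/n$, and we do not reach it. Our proof estimates each window of width $T^{1/2}$ separately.
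\end{rmk}

\subsection{Outline}
Section \ref{sec:pre} collects the facts we quote. The partially unfolded Kuznetsov formula is derived in \S\ref{sec:kuz}, and the test functions are constructed in \S\ref{sec:test}. The main estimate is Proposition \ref{prop:key} in \S\ref{sec:bounds}. Theorems \ref{thm:primes}, \ref{thm:main} and \ref{thm:gl3} are proved in \S\S\ref{sec:avg}, \ref{sec:expl} and \ref{sec:gl3}.

\section{Preliminaries on Automorphic Forms}\label{sec:pre}

We fix a small $\delta>0$, and then $\eps>0$ much smaller than $\delta$ and $\beta-1/2$. Constants $C$ depend only on $n$, while constants $c>0$ may depend on all fixed data. We write $A\preceq B$ for $A\ll T^{C\eps}B$, and $A\approx B$ for $|A|\preceq B\preceq|A|$. A quantity is \emph{negligible} if it is smaller than every power of $T$. GRH is assumed throughout.

\subsection{Regular parameters}\label{ss:reg}
Let $\xi\in\fa$ have distinct coordinates, and put $\Delta(\xi)=\prod_{i<j}|\xi_i-\xi_j|$. For $\theta\in\{\pm1\}^n$, let $I_\theta$ be the polynomial of degree at most $n-1$ with $I_\theta(\xi_j)=\theta_j$. Its coefficient of $x^{n-1}$ and its constant term are
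\[
\sum_j\theta_j\prod_{l\ne j}\frac1{\xi_j-\xi_l},\qquad\qquad\sum_j\theta_j\prod_{l\ne j}\frac{\xi_l}{\xi_l-\xi_j}.
\]
If $\theta_i\ne\theta_j$, both rational functions on $\fa$ have a pole along $\xi_i=\xi_j$. (Here we use $n\ge3$.) Hence neither vanishes identically.

Let $\cD$ be the product of their numerators for all nonconstant $\theta$, of the forms $\xi_i$ and $\xi_i-\xi_j$, and, when $n=3$, of the forms $2\xi_l^2+\xi_i\xi_j$ with $\{i,j,l\}=\{1,2,3\}$. Call $\xi$ \emph{$j$-regular} if
\[
|\xi|\le jT^{1+\eps}\quad\text{and}\quad|\cD(\xi/T)|\ge T^{-\eps}/j,
\]
and \emph{regular} if it is $3$-regular. For regular $\xi$ we have
\begin{equation}\label{eq:reg}
\xi_i\approx T,\qquad\xi_i-\xi_j\approx T,\qquad I_\theta(0)\approx1.
\end{equation}
Moreover the coefficient of $x^j$ in $I_\theta$ is $\preceq T^{-j}$, and for nonconstant $\theta$ the leading coefficient is $\approx T^{1-n}$.

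We use the local upper bound in Weyl's law (\cite[\S4]{LM}, \cite[\S5]{FL}):
\begin{equation}\label{eq:weyl}
\#\{\phi:|\xi_\phi-\xi|\le1\}\ll(1+|\xi|)^{n(n-1)/2}.
\end{equation}

\subsection{Representations and sums over primes}
By a \emph{representation} of $\GL(m)$ we mean an isobaric sum $\pi=\tau_1\boxplus\dots\boxplus\tau_r$ of unitary cuspidal representations. We write $r=r(\pi)$. By \cite{MW}, these are the only constituents of the automorphic $L^2$-space with nonzero Whittaker coefficients.

Let $\mu_j(\pi)$ be the coordinates of the infinitesimal character, and put $Q_\pi(s)=\prod_j(\mu_j(\pi)-s)$. Call $\pi$ regular if $m=n$, it is everywhere unramified, and $\operatorname{Im}\mu$ is regular. Unitarity then forces $\mu$ to be purely imaginary.

At an unramified prime, $s_\lambda(\pi_p)$ denotes the Schur polynomial of the Satake parameters. It vanishes if the partition $\lambda$ has more than $m$ parts. The power sums are
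\begin{equation}\label{eq:hook}
a_\pi(p^j)=\sum_{i=0}^{j-1}(-1)^is_{(j-i,1^i)}(\pi_p).
\end{equation}
The Satake parameters have modulus at most $p^{1/2-1/(n^2+1)}$ \cite{LRS}.

\begin{lemma}\label{lem:grh}
Let $\pi$ be a representation of $\GL(m)$, $m\le n$, of analytic conductor $T^{O(1)}$. Suppose that $\pi$ is cuspidal with $m\ge2$, or that all $|\mu_j(\pi)|\ge T^{1/2}$. For $1\le Y\le T^{O(1)}$,
\[
\sum_{\ell\ \mathrm{unramified}}\frac{\Lambda(\ell)a_\pi(\ell)}{\sqrt\ell}V\Big(\frac\ell Y\Big)\ll\log T,
\]
and the terms $\ell=p^j$ with $j>n$ contribute $\ll Y^{-c}\log^2T$.
\end{lemma}

\begin{proof}
The first bound follows from the explicit formula. A pole of $L(s,\pi)$ comes from a constituent $|\cdot|^{it}$. Then $|t|\ge T^{1/2}$, so the pole contributes negligibly. The ramified primes contribute $O(\log T)$.

For the second bound we may take $\pi$ cuspidal. Let $b_p$ be the largest modulus of a Satake parameter. By unitarity at most $n/2$ parameters have modulus greater than $1$. Newton's identities for these give $b_p\ll1+\sum_{i\le n/2}|a_\pi(p^i)|^{1/i}$. Since $|a_\pi(p^i)|^2\le n^2p^i$, it follows that
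\[
(b_p^2/p)^{n/2}\ll p^{-n/2}+\sum_{i\le n/2}|a_\pi(p^i)|^2p^{-i}.
\]
By \cite{LRS}, $|a_\pi(p^j)|p^{-j/2}\ll(b_p^2/p)^{n/2}Y^{-c}$ when $j>n$ and $p^j\asymp Y$. Finally, the explicit formula for $L(s,\pi\times\tilde\pi)$, whose logarithm has nonnegative coefficients, gives $\sum_{\ell\le T^{O(1)}}\Lambda(\ell)|a_\pi(\ell)|^2/\ell\ll\log^2T$.
\end{proof}

The usual Borel--Carath\'eodory argument \cite[\S5.7]{IK}, which does not need the Ramanujan conjecture, shows that $\cL_\phi=(2+|\xi_\phi|)^{o(1)}$. It also gives the Lindel\"of bound for $L(s,\phi\times\tilde\phi)$ when $\phi$ is regular.

\subsection{Whittaker functions}
Let $G=\GL_n$, with centre $Z$ and upper unipotent subgroup $N$. Put $K=O(n)$, $K_p=G(\Z_p)$ and $K_f=\prod K_p$. Let $\chi(u)=e(\sum u_{i,i+1})$ on $N(\A)$, where $e$ is the standard character of $\A/\Q$. Let $\delta_G$ be the modular character of the Borel subgroup. For $y\in\R_{>0}^{n-1}$ put
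\[
a=\operatorname{diag}(a_1,\dots,a_n),\qquad a_i=y_i\cdots y_{n-1},\quad a_n=1,\qquad\text{so that }\det a=\prod y_i^i.
\]
Let $W_\phi$ be the $\chi$-Whittaker coefficient of the $L^2$-normalized form $\phi$, and put $\widetilde W_\phi=\delta_G^{-1/2}W_\phi$ on the real torus. The Rankin--Selberg method \cite{JS} gives
\begin{equation}\label{eq:RS}
\int|\widetilde W_\phi(a)|^2\det a\,d^\times y=c_n/\cL_\phi.
\end{equation}
By Stade's formula \cite{St}, for tempered $\mu$ and $s>0$,
\begin{equation}\label{eq:stade}
\int|\widetilde W_\phi(a)|^2(\det a)^s\,d^\times y=c(\phi)\,\Gamma_\R(ns)^{-1}\prod_{i,j}\Gamma_\R(s+\mu_i-\mu_j).
\end{equation}
For tempered $\mu$, the Casimir equation reads
\begin{equation}\label{eq:toda}
\Big(-\nabla^2+2\sum_i(2\pi y_i)^2\Big)\widetilde W_\phi=|\xi_\phi|^2\,\widetilde W_\phi,
\end{equation}
where $\nabla$ is the Euclidean gradient in the variable $\log a$, taken modulo the centre.

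Let $\lambda$ be a partition with fewer than $n$ parts, and put $p^\lambda=\operatorname{diag}(p^{\lambda_i})$. Let $W_p^\lambda$ be the $Z$-invariant, $(N,\chi)$-equivariant, right $K_p$-invariant function that is supported on $ZNp^\lambda K_p$ and equals $\delta_G^{1/2}(p^\lambda)$ at $p^\lambda$. It has norm $1$. By Shintani's formula \cite{Sh}, it is the image of $W_p^0$ under the Hecke operator that acts on unitary representations by $\overline{s_\lambda}$. The same holds for the analogous functions $W^\lambda_{H,p}$ on $H=\GL_m$, defined without the centre; these are zero if $\lambda$ has more than $m$ parts.

For a family $\bl=(\lambda_p)$, almost all zero, we write
\[
W_f^\bl=\bigotimes_pW_p^{\lambda_p},\qquad s_\bl(\pi)=\prod_ps_{\lambda_p}(\pi_p),\qquad\|\bl\|=\prod_pp^{|\lambda_p|}.
\]

Finally, let $E_{ij}$ be the matrix units in $\mathfrak{gl}_m$. The Capelli element $\mathcal C_m(s)$ is the column determinant of the matrix $\big(E_{ij}+(\frac{m+1}2-j-s)\delta_{ij}\big)$. It is central in the enveloping algebra and acts on $\pi$ by $Q_\pi(s)$ \cite{HU}.

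\section{The $\GL(n)$ Kuznetsov Formula}\label{sec:kuz}

Let $W,W'$ be smooth functions on $G(\A)$ that satisfy $W(zug)=\chi(u)W(g)$ and are compactly supported modulo $ZN(\A)$. Put
\[
P_W(g)=\sum_{\gamma\in ZN(\Q)\bs G(\Q)}W(\gamma g).
\]
Measures are chosen compatibly, with $\mathrm{vol}(\sU(\Q)\bs\sU(\A))=1$ for unipotent groups $\sU$. The basis vectors $e_i$ are rows or columns as the context requires.

Let $1\le m<n$ and $k=n-m$. Embed $H=\GL_m$ in the lower right corner of $G$, and put $N_H=N\cap H$. Let $N_k$ be the upper left $k\times k$ block of $N$. Split the upper right $k\times m$ block as $\sU_0\sU_1$, where $\sU_1$ is its last row and $\sU_0$ consists of the other rows. Put
\[
\sV=N_k\sU_0,\qquad w=\begin{pmatrix}0&1_m\\1_k&0\end{pmatrix},\qquad\cX=Z\sV(\A)H(\Q)\bs G(\A),
\]
and define
\[
\Theta_W(g)=\sum_{\gamma\in N_H(\Q)\bs H(\Q)}\int_{\sU_0(\A)}W(wx\gamma g)\,dx,\qquad
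\Theta'_{W'}(g)=\sum_{\gamma\in N_H(\Q)\bs H(\Q)}W'(\gamma g).
\]
Both functions are $H(\Q)$-invariant and transform by $\chi$ under $\sV(\A)$.

\begin{prop}\label{prop:kuz}
We have
\[
\langle P_W,P_{W'}\rangle=\langle W,W'\rangle+\sum_{m=1}^{n-1}\cK_m,\qquad\cK_m=\int_\cX\Theta_W\,\overline{\Theta'_{W'}}.
\]
\end{prop}

\begin{proof}
Unfolding $P_{W'}$ turns the left side into
\[
\int_{ZN(\A)\bs G(\A)}\overline{W'(g)}\int_{N(\Q)\bs N(\A)}P_W(ug)\bar\chi(u)\,du\,dg.
\]
A double coset in the sum defining $P_W$ contributes zero unless it is represented by a block antidiagonal matrix with scalar blocks \cite{Fr}. The scalar matrices give $\langle W,W'\rangle$. Every other such matrix lies in exactly one of the sets $ZNwHN$, where $k$ is the size of its lower left block.

Modulo $ZN(\Q)$, this set is represented by the elements $w\gamma u$ with $\gamma\in N_H(\Q)\bs H(\Q)$ and $u\in\sU_0\sU_1(\Q)$. The sum over $u$ unfolds the integral over $\sU_0\sU_1$. The integrand is constant along $N_k$. The integral over $\sU_0(\A)$ produces $\Theta_W$, and the integrals over $\sU_1(\A)$ and $N_H(\Q)\bs N_H(\A)$ combine with the integral over $g$. We obtain the integral of $\Theta_W\overline{W'}$ over $Z\sV(\A)N_H(\Q)\bs G(\A)$, which folds up to $\cK_m$. Everything converges absolutely, by compactness of the supports.
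\end{proof}

The vectors
\[
\br(g)=e_kg,\qquad\bc(g)=g^{-1}e_1
\]
are invariant under $\sV H(\A)$ on the left. The next lemma shows that the integral over $\sU_0$ costs nothing in mean square.

\begin{lemma}\label{lem:root}
Suppose that for each $g$ at most $B$ terms of $P_W(g)$ are nonzero. Let $\Phi\ge0$ be a measurable function of a row and a column, with $\Phi(z\br,z^{-1}\bc)=\Phi(\br,\bc)$ for ideles $z$. Then
\begin{align}
\int_\cX|\Theta'_{|W|}|^2\,\Phi(\br,\bc)&\le B\int_{ZN(\A)\bs G(\A)}|W(g)|^2\int_{\A^m}\Phi\big((e_k+u)g,\,g^{-1}e_1\big)\,du\,dg,\label{eq:rootA}\\
\int_\cX|\Theta_W|^2\,\Phi(\br,\bc)&\le B\int_{ZN(\A)\bs G(\A)}|W(g)|^2\int_{\A^m}\Phi\big(e_ng,\,g^{-1}(e_{m+1}+v)\big)\,dv\,dg.\label{eq:rootB}
\end{align}
Here $u$ runs over the span of $e_{k+1},\dots,e_n$, and $v$ over the span of $e_1,\dots,e_m$.
\end{lemma}

\begin{proof}
The first bound follows from the Cauchy--Schwarz inequality in $\gamma$ and unfolding.

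For the second, replace $g$ by $w^{-1}g$. Then $H$ becomes the upper left block, $N_k$ the lower right block, and the weight becomes $\Phi(e_ng,g^{-1}e_{m+1})$. For $i>m$, let $\sX_i$ and $\sY_i$ be the unipotent groups whose off-diagonal entries occupy the first $m$ places of the $i$th row and of the $i$th column, respectively. For $m\le i<n$ put
\[
\sV_i=N_k\,\sX_{m+1}\cdots\sX_i\,\sY_{i+2}\cdots\sY_n.
\]
This is the unipotent radical of a parabolic subgroup. The character $\chi$ of $N_k$ extends to it, trivially on the other factors. Define
\[
\Theta_m(g)=\sum_{\gamma\in N_H(\Q)\bs H(\Q)}W(\gamma g),\qquad\Theta_i(g)=\int_{\sX_i(\A)}\Theta_{i-1}(xg)\,dx.
\]
The integrands have compact support, since the entries of $x$ occur among the minors of the last rows of $x$. Each $\Theta_i$ is $H(\Q)$-invariant and transforms by $\chi$ under $\sV_i(\A)$, and $\Theta_{n-1}(wg)=\Theta_W(g)$.

For $x\in\sX_i$ and $y\in\sY_{i+1}$, the commutator of $x$ and $y$ has the single off-diagonal entry $x\cdot y$, in position $(i,i+1)$. Hence $\Theta_{i-1}(xyg)=e(x\cdot y)\Theta_{i-1}(xg)$, and Plancherel's theorem gives
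\[
\int_{\sY_{i+1}(\A)}|\Theta_i(yg)|^2\,dy=\int_{\sX_i(\A)}|\Theta_{i-1}(xg)|^2\,dx.
\]
The group $\sV_i\sY_{i+1}=\sV_{i-1}\sX_i$ is normalized by $H$, and it fixes both the row $e_n$ and the column $e_{m+1}$. Therefore the integral of $|\Theta_i|^2\Phi$ over $Z\sV_i(\A)H(\Q)\bs G(\A)$ is independent of $i$. For $i=m$, apply the Cauchy--Schwarz inequality in $\gamma$ and unfold, using $N=\sV_m\sY_{m+1}N_H$.
\end{proof}

\section{Choice of Test Function and Bounds}\label{sec:test}

\subsection{Wave packets}
Put $\eta=T^{-1/2}$. Let $J$ be the symmetric tridiagonal matrix with diagonal $t\in\fa$ and off-diagonal entries $2\pi y_i>0$, and let $\xi(J)$ be its ordered spectrum. Let $f_\eta$ be the $L^2$-normalized dilate, to scale $\eta$, of a fixed real bump function on $\fa$. Define $W_J$ on $G(\R)$ by
\[
W_J(zuae^x\kappa)=\chi(u)\,\delta_G^{1/2}(ae^x)\,f_\eta(x)\,e^{i\langle t,x\rangle}\qquad(x\in\fa,\ \kappa\in K).
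\]
It has norm $1$. Let $W^\flat$ be its product with an even bump function of $\kappa$ that has integral $1$ and lives at scale $\eta$ around $\pm1$. With $R$ denoting right translation,
\begin{equation}\label{eq:flat}
W_J=\int_KR(\kappa)W^\flat\,d\kappa,\qquad\|W^\flat\|^2\asymp\eta^{-\dim K}.
\end{equation}
The support of $W^\flat$ lies in $ZNa\,\cU$, where $\cU$ is an $O(\eta)$-neighbourhood of $1$. Let $W_+$ be $\sup|W^\flat|$ times the indicator function of this set. Then $\|W_+\|\ll\|W^\flat\|$. When no finite component is indicated, it is $W_f^0$.

Until \S\ref{ss:avgJ} we assume that $\|J\|\preceq T$ and that all $y_i\approx T$.

\begin{lemma}\label{lem:symbol}
For bounded $E_1,\dots,E_j\in\mathfrak{gl}_n(\R)$,
\[
\Big|\prod_{l=1}^j\big(R(E_l)-i\tr(JE_l)\big)W^\flat\Big|\ll_j\big(T^{1/2+C\eps}\big)^j\,W_+.
\]
\end{lemma}

\begin{proof}
Near $N\cU$ write $W^\flat(ag)=e^{i\varphi(g)}f(g)$, where $\varphi(ue^x\kappa)=2\pi\sum y_iu_{i,i+1}+\langle t,x\rangle$. The amplitude $f$ is left $N$-invariant, and each derivative of it costs $O(\eta^{-1})$. The function $R(E)\varphi$ is left $N$-invariant and all its derivatives are $O(\|J\|)$. By the Iwasawa decomposition of $E$, its value at $1$ is $\tr(JE)$. So $R(E)-i\tr(JE)$ replaces $f$ by an amplitude of the same kind, multiplied by $O(\eta\|J\|+\eta^{-1})$.
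\end{proof}

\begin{lemma}\label{lem:overlap}
If $\|\bl\|\preceq1$, then for each $g$ at most $2^n$ classes $\gamma\in ZN(\Q)\bs G(\Q)$ send $g$ into the support of $\big(\int_KR(\kappa)W_+\,d\kappa\big)\otimes W_f^\bl$.
\end{lemma}

\begin{proof}
On this support, the simple roots of the Iwasawa torus component have adelic absolute value at least $y_i/(2\|\bl\|)>1$. So the standard flag is the canonical filtration of the associated lattice \cite{Gr}. Two translates in the support therefore differ by a rational upper triangular matrix. The finite components force its diagonal to be a scalar times a vector of signs.
\end{proof}

\subsection{Support of the Kloosterman terms}
Let $\|\cdot\|$ also denote the adelic height of a vector: the Euclidean norm at $\infty$ times the maximum norms at the primes. Take $W=W_\infty\otimes W_f^\bl$ and $W'=W'_\infty\otimes W_f^0$, where each archimedean component is $W_J$ or a $K$-translate of $W^\flat$. On the supports of $W$ and $W'$ we have, respectively,
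\[
\|e_ng\|\asymp\big(\|\bl\|\,|\det g|_\A/\det a\big)^{1/n},\qquad
\|g^{-1}e_1\|\asymp a_1^{-1}\big(\det a/|\det g|_\A\big)^{1/n}.
\]
Since $e_nwx\gamma=e_k$ and $\gamma e_1=e_1$, it follows that
\begin{equation}\label{eq:height}
\Theta_W(g)\Theta'_{W'}(g)\ne0\quad\Longrightarrow\quad\|\br(g)\|\,\|\bc(g)\|\asymp\|\bl\|^{1/n}/a_1.
\end{equation}
Such a $g$ lies in $Z\sV H(\A)\,uag_0\,K_f$, with $u\in\sU_1(\A)$ and $g_0\in\cU K$. Let $d$ be the common denominator of the finite part of $u$, and put
\[
\tilde u=a^{-1}u_\infty a,\qquad\tilde\br=e_k\tilde u=(0,\dots,0,1,\tilde u_{k+1},\dots,\tilde u_n).
\]
Then
\begin{equation}\label{eq:height2}
\|\br(g)\|\,\|\bc(g)\|\asymp d\,a_k|\tilde\br|/a_1,\qquad a_k\approx T^m.
\end{equation}

\subsection{The spectral measure}
Let $\nu_J$ be the spectral measure of $P_{W_J}$. It lives on everywhere unramified representations of $\GL(n)$ with trivial central character. We have
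\begin{equation}\label{eq:nu}
\nu_J(\{\phi\})=|\langle P_{W_J},\phi\rangle|^2,\qquad\int\overline{s_\bl}\,d\nu_J=\langle P_{W_J\otimes W_f^\bl},P_{W_J}\rangle.
\end{equation}
Let $\mu_{ST}$ be the product over all primes of the Sato--Tate measures for $SU(n)$.

\begin{lemma}\label{lem:nu}
\emph{(a)} The measure $\nu_J$ is a probability measure, and $\int s_\bl\,d\nu_J=\int s_\bl\,d\mu_{ST}$ whenever $\|\bl\|\le T^{3n/4}$.

\emph{(b)} Outside a set of negligible measure, the following holds. If $\xi(J)$ or $\pi$ is regular, then $\mu(\pi)=i\xi(J)+O(T^{1/2+C\eps})$.
\end{lemma}

\begin{proof}
(a) By \eqref{eq:height} and \eqref{eq:height2}, $\cK_m=0$ unless $T\preceq\|\bl\|^{1/n}$. Only the identity term of Proposition \ref{prop:kuz} remains. It equals $1$ if $\bl=0$ and vanishes otherwise.

(b) Let $|s|\preceq T$. Apply $(\mathcal C_n(s)-\det(iJ-s))^j$ to \eqref{eq:flat}. Lemmas \ref{lem:symbol} and \ref{lem:overlap} give
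\[
\int|Q_\pi(s)-\det(iJ-s)|^{2j}\,d\nu_J\ll_jT^{O(1)}\big(T^{n-1/2+C\eps}\big)^{2j},
\]
where the first exponent is independent of $j$. Use Chebyshev's inequality at $n+1$ equally spaced points of a circle of radius $\approx T$, and interpolate. The two polynomials then differ by $\preceq T^{n-1/2}$ throughout the disc. The roots of one of them are spaced $\approx T$ apart, so Rouch\'e's theorem finishes the proof.
\end{proof}

All functions that we integrate against $\nu_J$ are bounded by $T^{O(1)}$, so the exceptional set will be ignored.

\subsection{Averaging over $J$}\label{ss:avgJ}
Call $J$ \emph{good} if $\xi(J)$ is $2$-regular and $\det a\ge T^{-2\eps}\Delta(\xi(J))$. For good $J$ we have $y_i\approx T$, and $\nu_J$ lives on regular representations. For arbitrary $J$, we define $\nu_J(\{\phi\})$ by \eqref{eq:nu}.

\begin{lemma}\label{lem:res}
There is a measure $d\omega(J)=c_T\det a\,d^\times y\,dt$, with $c_T\asymp1$, such that:

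\emph{(a)} $\int\nu_J(\{\phi\})\,d\omega(J)=1/\cL_\phi$ for every cusp form $\phi$;

\emph{(b)} if $\xi_\phi$ is $1$-regular, the matrices $J$ that are not good contribute $O(T^{-c}/\cL_\phi)$ to this integral;

\emph{(c)} the image of $\omega$ under $J\mapsto\xi(J)$ is a multiple of $\Delta(\xi)\,d\xi$, with constant $\asymp1$, and in each $2$-regular fibre the good $J$ have proportion $1-O(T^{-c})$.
\end{lemma}

\begin{proof}
(a) We have $\langle P_{W_J},\phi\rangle=\int_\fa f_\eta(x)e^{i\langle t,x\rangle}\overline{\widetilde W_\phi(ae^x)}\,dx$. Apply Plancherel's theorem in $t$, integrate over $y$, and use \eqref{eq:RS}.

(b) Let $\E_\phi$ denote the mean with respect to the probability measure $\cL_\phi\,\nu_J(\{\phi\})\,d\omega$. The computation in (a), with \eqref{eq:stade} at $s=1/2$ and $s=1$ and Stirling's formula, gives
\[
\E_\phi(\det a)^{-1/2}\ll\Delta(\xi_\phi)^{-1/2}.
\]
Put $F(x)=\widetilde W_\phi(ae^x)$, and let $\mathcal V$ be the potential in \eqref{eq:toda}. Integration by parts gives
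\[
\int|\nabla(f_\eta F)|^2+\mathcal V|f_\eta F|^2=\int\big(|\xi_\phi|^2f_\eta^2+|\nabla f_\eta|^2\big)|F|^2.
\]
Since $\tr J^2=|t|^2+2\sum(2\pi y_i)^2$, this yields $\E_\phi\tr J^2\ll|\xi_\phi|^2+T$. So with probability $1-O(T^{-c})$ we have $\|J\|\le T^{1+2\eps}$ and $\det a\ge T^{-\eps}\Delta(\xi_\phi)$. For such $J$ all $y_i\approx T$. By Lemma \ref{lem:nu}(b), we may then assume $\xi(J)=\xi_\phi+O(T^{1/2+C\eps})$ at negligible cost, and $J$ is good.

(c) Let $q_1,\dots,q_n>0$ be the last coordinates of the unit eigenvectors of $J$. By \cite[Lemmas 2.7 and 2.9]{DE}, $(\xi,q)$ are coordinates on the set of $J$. Up to constant factors, $\det a=\Delta(\xi)\prod q_i$ and $\det a\,d^\times y\,dt=\Delta(\xi)\,d\xi\,dq$, where $dq$ is the surface measure on the sphere.
\end{proof}

\section{Bounds for the Kloosterman and Eisenstein Contributions}\label{sec:bounds}

In this section $J$ is good, and $I_\theta$ is formed with $\xi=\xi(J)$.

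\subsection{The Kloosterman contributions}
Let $1\le X\le T^{n^2-1-\delta}$. Consider a set of pairs $(p,\lambda)$, where $\lambda\ne0$ has fewer than $n$ parts, $|\lambda|\le2n$, and
\begin{equation}\label{eq:pcond}
p^{|\lambda|}\asymp X,\qquad p\ge T^\delta\max\big(1,X^{1/n}T^{-3/2}\big).
\end{equation}
For real coefficients $c_{p,\lambda}\ll\log T$, put
\[
\cP(\pi)=\sum c_{p,\lambda}\,s_\lambda(\pi_p),\qquad\cP^*(\sigma)=\sum c_{p,\lambda}\big(X/p^{|\lambda|}\big)^{1/2}s_\lambda(\sigma_p).
\]
Call a representation $\sigma$ of $\GL(m)$, $m<n$, \emph{dual} if it has conductor $T^{O(1)}$, is unramified at these primes, and satisfies
\begin{equation}\label{eq:dual}
Q_\sigma(ix)=\Xi\,\big(I_\theta(x)+O(T^{-1/2+C\eps})\big)\qquad(x\in\mathbb C,\ |x|\le T).
\end{equation}
Here $\Xi$ is some number with $T^m\preceq|\Xi|\preceq X^{1/n}$, and $\theta$ is some sign vector, constant unless $m=n-1$. By \eqref{eq:reg}, $Q_\sigma$ has no zero of modulus at most $T^{1/2}$. That is,
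\begin{equation}\label{eq:large}
|\mu_j(\sigma)|\ge T^{1/2}\qquad\text{for every dual }\sigma.
\end{equation}

\begin{prop}\label{prop:key}
Suppose that $\cP^*(\sigma)\preceq1$ for every dual $\sigma$, and let $\|\bl'\|\preceq1$. Then
\[
\int s_{\bl'}\,\cP\,d\nu_J\preceq T^{-\delta/(2n)}.
\]
\end{prop}

\begin{proof}
For $\kappa\in K$ put
\[
W=R(\kappa^{-1})W^\flat\otimes W_f^{\bl'},\qquad W'=W^\flat\otimes W_f^0.
\]
By \eqref{eq:pcond}, none of our primes divides $\|\bl'\|$. Let $W^{p,\lambda}$ be obtained from $W$ by replacing $W_p^0$ with $W_p^\lambda$. By \eqref{eq:flat} and \eqref{eq:nu}, the complex conjugate of our integral is
\[
\int_KS(\kappa)\,d\kappa,\qquad S(\kappa)=\sum c_{p,\lambda}\langle P_{W^{p,\lambda}},P_{W'}\rangle.
\]

\smallskip\noindent\textbf{Step 1: Localizing $\kappa$.}
The operators $R(E)$ are skew-adjoint and commute with the Hecke operators. In the sense of Lemma \ref{lem:symbol}, they act on $W'$ by $i\tr(JE)$ and on $W$ by $i\tr(\kappa^{-1}J\kappa E)$. Repeated integration by parts shows that $S(\kappa)$ is negligible unless $\|\kappa^{-1}J\kappa-J\|\preceq T^{1/2}$. The eigenvalues of $J$ are spaced $\approx T$ apart, so this condition implies
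\begin{equation}\label{eq:kappa}
\|\kappa-I_\theta(J)\|\preceq\eta\qquad\text{for some }\theta.
\end{equation}
These $\kappa$ have measure $\preceq\eta^{\dim K}$. By \eqref{eq:flat}, it suffices to prove for them that
\begin{equation}\label{eq:goal}
S(\kappa)\preceq T^{-\delta/(2n)}\|W^\flat\|^2.
\end{equation}
There are two cases.
\begin{itemize}
\item \emph{Case A: $\theta$ is constant.} Then $\|\kappa\mp1\|\preceq\eta$.
\item \emph{Case B: $\theta$ is not constant.} The $(n,1)$ entry of $I_\theta(J)$ is the leading coefficient of $I_\theta$ times $\prod2\pi y_i$. Hence $\kappa_{n1}\approx1$.
\end{itemize}
Apply Proposition \ref{prop:kuz} to each term of $S(\kappa)$. The identity terms vanish, because the supports at $p$ are disjoint. Fix $m$, and let $S_m$ be the total contribution of the terms $\cK_m$.

\smallskip\noindent\textbf{Step 2: The support.}
Let $\cR$ be the set of $g$ such that the real components of $\br(g)$ and $\bc(g)$ make angles $O(\eta)$ with $\pm e_n\kappa$ and $\pm e_1$, and such that
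\[
\|\br(g)\|\,\|\bc(g)\|\approx X^{1/n}/a_1.
\]
By \eqref{eq:height} and the supports of $W$ and $W'$, every integrand in $S_m$ is supported in $\cR$. The set $\cR$ is invariant under $Z\sV H(\A)$ on the left.

The space $\cX$ is fibred over $Z\sV H(\A)\bs G(\A)$. The fibre through $g$ consists of the points $bg$ with $b\in H(\Q)\bs H(\A)$, and it carries the measure $|\det b|^{k-1}db$. Consider a fibre in $\cR$ on which $\Theta'_{W'}$ is not identically zero. Up to right translation by $K_f$, it is represented by $g=uag_0$ with $g_0\in\cU$. By \eqref{eq:height2} and \eqref{eq:kappa},
\begin{equation}\label{eq:fibre}
d\,a_k|\tilde\br|\approx X^{1/n},\qquad\big|\,\tilde\br/|\tilde\br|\mp e_nI_\theta(J)\,\big|\preceq\eta.
\end{equation}
Recall that $\tilde\br$ has $k-1$ initial zeros, followed by $1$. In Case A this forces $|\tilde\br|^{-1}\preceq\eta$. In Case B it forces $k=1$ and $|\tilde\br|\approx1$. Consequently
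\begin{equation}\label{eq:d}
d\preceq\eta X^{1/n}T^{-m}\ \text{ in Case A},\qquad d\preceq X^{1/n}T^{-m}\text{ with }m=n-1\ \text{ in Case B}.
\end{equation}
In both cases \eqref{eq:pcond} gives $p>d$. So $g_p\in K_p$ for all our primes $p$.

\smallskip\noindent\textbf{Step 3: The Hecke operators on a fibre.}
Put
\[
F(b)=|\det b|^{(k-1)/2}\Theta_W(bg),\qquad F'(b)=|\det b|^{(k-1)/2}\Theta'_{W'}(bg).
\]
Define $F^{p,\lambda}$ and $F'_+$ in the same way from $W^{p,\lambda}$ and $W_+$. The functions $F$ and $F'$ are right invariant under the principal congruence subgroup of $H$ of level $d$. We claim that for $b\in H(\Q_p)$,
\begin{equation}\label{eq:local}
|\det b|_p^{(k-1)/2}\int_{\sU_0(\Q_p)}W_p^\lambda(wxb)\,dx=p^{-|\lambda|/2}\,W^\lambda_{H,p}(b).
\end{equation}
Moving $x$ past $b$ produces the Jacobian $|\det b|_p^{-(k-1)}$ and the argument
\[
wbx=\begin{pmatrix}0&b\\1_k&x\end{pmatrix},\qquad\text{where the last row of }x\text{ is zero.}
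\]
Suppose that this lies in $zNp^\lambda K_p$. The last row shows that $z$ is a unit. The $k\times k$ minors of the last $k$ rows then have maximum norm $p^{-\lambda_{m+1}-\dots-\lambda_n}$. These minors include $1$ and, up to sign, every entry of $x$. So $\lambda$ has at most $m$ parts and $x$ is integral. The left side of \eqref{eq:local} is therefore
\[
|\det b|_p^{-(k-1)/2}\,W_p^\lambda\big(\operatorname{diag}(b,1_k)\big)=|\det b|_p^{1/2}\,W_{H,p}^\lambda(b),
\]
which proves the claim.

Thus $F^{p,\lambda}$ is $p^{-|\lambda|/2}$ times the image of $F$ under the Hecke operator of $H$ with eigenvalues $\overline{s_\lambda}$. Let $\nu'$ be the spectral measure of $F'$ in $L^2(H(\Q)\bs H(\A))$. As $F'$ is a Poincar\'e series for a generic character, $\nu'$ lives on representations of $\GL(m)$ in our sense. Their finite conductors are $d^{O(1)}$, and they are unramified outside $d$. We obtain
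\begin{equation}\label{eq:fib1}
\Big|\sum c_{p,\lambda}\langle F^{p,\lambda},F'\rangle\Big|\le X^{-1/2}\,\|F\|\Big(\int|\cP^*|^2\,d\nu'\Big)^{1/2}.
\end{equation}

\smallskip\noindent\textbf{Step 4: The measure $\nu'$ lives on dual representations.}
Let $|s|\le T$, and index $\mathfrak{gl}_m$ by $k<i,j\le n$. The element $\mathcal C_m(s)$ is fixed by $\Ad(a)$. So it acts on $b\mapsto\Theta'_{W'}(bg)$ by applying $\Ad(g_0^{-1})\Ad(\tilde u^{-1})\mathcal C_m(s)$ to $W^\flat$. The power of $|\det b|$ in $F'$ only shifts $s$ by $O(1)$. We have
\[
\Ad(\tilde u^{-1})E_{ij}=E_{ij}-\tilde u_iE_{kj}.
\]
In the column determinant, all terms with two or more factors $\tilde u_i$ cancel, by antisymmetry in the row indices. Hence $\Ad(\tilde u^{-1})\mathcal C_m(s)$ is \emph{linear} in $\tilde\br$.

Replacing each $E_{jl}$ by $iJ_{jl}$ in its part of top degree gives a polynomial $q(s)$. This is the determinant of the $(m+1)\times(m+1)$ matrix whose columns are $\tilde\br$ and the last $m$ columns of $iJ-s$, all restricted to rows $k,\dots,n$. Conjugation by $g_0$ changes each $E_{jl}$ by $O(\eta)$. Lemma \ref{lem:symbol} therefore gives
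\begin{equation}\label{eq:mom}
\int|Q_\sigma(s)-q(s)|^{2j}\,d\nu'(\sigma)\ll_j\big(|\tilde\br|\,T^{m-1/2+C\eps}\big)^{2j}\,\|F'_+\|^2.
\end{equation}

By \eqref{eq:fibre}, replacing $\tilde\br$ by $\pm|\tilde\br|\,e_nI_\theta(J)$ changes $q(s)$ by $\preceq|\tilde\br|T^{m-1/2}$. We evaluate the determinant whose first column is $I_\theta(J)e_n$, at $s=ix$. In Case A it reduces to a triangular determinant and equals $\pm i^m\prod_{l=k}^{n-1}2\pi y_l$. In Case B, Cramer's rule gives
\[
\det(iJ-ix)\,\big((iJ-ix)^{-1}I_\theta(J)\big)_{1n}=\pm i^{n-1}\Big(\prod_l2\pi y_l\Big)I_\theta(x).
\]
Here we used that the $j$th spectral projector of $J$ has $(1,n)$ entry $\prod_l2\pi y_l\big/\prod_{l\ne j}(\xi_j-\xi_l)$. In both cases $q(ix)$ has the form \eqref{eq:dual}, with $\Xi\approx|\tilde\br|T^m\approx X^{1/n}/d$.

Now apply Chebyshev's inequality to \eqref{eq:mom} at $m+1$ equally spaced points of the circle $|s|=T$, and interpolate. We find that \eqref{eq:dual} holds outside a set whose measure is negligible compared with $\|F'_+\|^2$. It also bounds the coefficients of $Q_\sigma$, and hence the archimedean conductor, by $T^{O(1)}$. So these $\sigma$ are dual. On the exceptional set we use the trivial bound $\cP^*\ll T^{O(1)}$. Thus \eqref{eq:fib1} is $\preceq X^{-1/2}\|F\|\,\|F'_+\|$.

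\smallskip\noindent\textbf{Step 5: Volumes.}
The Cauchy--Schwarz inequality over the set of fibres gives
\[
S_m\preceq X^{-1/2}\Big(\int_{\cX\cap\cR}|\Theta_W|^2\Big)^{1/2}\Big(\int_{\cX\cap\cR}|\Theta'_{W_+}|^2\Big)^{1/2}.
\]
We apply Lemma \ref{lem:root}, with $B=2^n$ by Lemma \ref{lem:overlap}, and with $\Phi$ the indicator function of the conditions defining $\cR$.

In \eqref{eq:rootA} we may take $g=ag_0$. The finite parts of $u$ with denominator $d$ have measure at most $d^m$. The real vector $(e_k+u_\infty)a$ has length $\approx X^{1/n}/d$, lies in a cone of aperture $\preceq\eta$, and has $k$th coordinate $a_k$. In Case A, its last coordinate ranges over a set of measure $\preceq X^{1/n}/d$, and its other $m-1$ free coordinates over sets of measure $\preceq\eta X^{1/n}/d$. In Case B, all $m$ free coordinates range over sets of measure $\preceq\eta X^{1/n}/d$. We have $a_{k+1}\cdots a_n\approx T^{m(m-1)/2}$. Summing over $d$ in the range \eqref{eq:d}, we find in both cases that the inner integral is
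\begin{equation}\label{eq:vol}
\preceq X^{(m+1)/n}\,\eta^m\,T^{-m(m+1)/2}=X^{(m+1)/n}\,T^{-m(m+2)/2}.
\end{equation}

In \eqref{eq:rootB} we may take $g$ with real component $ag_0\kappa$ and finite components $p^{\lambda'_p}$. The latter change heights only by a factor $\approx1$. If $d$ is the denominator of $v$, then the vector $a_1a^{-1}(e_{m+1}+v_\infty)$ has length $\approx X^{1/n}/d$ and lies in a cone of aperture $O(\eta)$ about $\pm\kappa e_1$. Its $(m+1)$th coordinate is $a_1/a_{m+1}\approx T^m$, and its $j$th coordinate is $v_j$ times $a_1/a_j\approx T^{j-1}$. This is the same configuration as before, so \eqref{eq:vol} holds again. Therefore
\[
S_m\preceq X^{(2m+2-n)/(2n)}\,T^{-m(m+2)/2}\,\|W^\flat\|^2.
\]

For $m=n-1$, the factor in front of $\|W^\flat\|^2$ is $(X/T^{n^2-1})^{1/2}\le T^{-\delta/2}$. If $2m+2\le n$, it is at most $T^{-3/2}$. In the remaining cases $k\ge2$, and
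\[
m(m+2)-n(2m+2-n)=k(k-2)\ge0.
\]
So the factor is at most $(X/T^{n^2})^{(2m+2-n)/(2n)}\le T^{-1/(2n)}$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{The continuous spectrum}
Let $\widetilde V$ denote the Mellin transform of $V$.

\begin{prop}\label{prop:eis}
We have $\int(r(\pi)-1)\,d\nu_J\ll T^{-1/4}\log T$. In particular, the continuous spectrum has $\nu_J$-measure $O(T^{-1/4}\log T)$.
\end{prop}

\begin{proof}
Take $Y=T^{1/2}$ and a nonzero $V\ge0$, and put $B(\pi)=\sum_\ell\Lambda(\ell)|a_\pi(\ell)|^2V(\ell/Y)$. For regular $\pi$, the function $L(s,\pi\times\tilde\pi)$ has a pole of order $r(\pi)$ at $1$. Its other poles lie at points $1+\mu_i-\mu_j$, of height $\approx T$. Hence
\[
B(\pi)=r(\pi)\widetilde V(1)Y+O(Y^{1/2}\log T).
\]
On the other hand, $|a_\pi(\ell)|^2$ is a combination of functions $s_\bl$ with $\|\bl\|\le\ell^n$. Its Sato--Tate mean is $1$ if $\ell$ is prime and $O(1)$ in general. Lemma \ref{lem:nu}(a) gives $\int B\,d\nu_J=\widetilde V(1)Y+O(Y^{1/2}\log T)$. Compare the two formulas.
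\end{proof}

\section{Proof of Theorem \ref{thm:primes}}\label{sec:avg}

\subsection{From the family to a single $J$}
Put $\cM=T^{n(n-1)/2}M^{n-1}$. Multiply $h_T$ by a cutoff, to obtain a function $h^\circ$ with the following properties. It is supported on $1$-regular $\xi$ with $|\xi-Tx_0|\le MT^\eps$. Its Lipschitz constant is $\preceq1/M$. It equals $h_T$ wherever $|\xi-Tx_0|\le MT^\eps/2$ and $|\cD(\xi/T)|\ge2T^{-\eps}$.

The set of $x$ with $|x|\le R$ and $|\cD(x)|\le2T^{-\eps}$ has measure $\ll R^{O(1)}T^{-c}$. Hence, by \eqref{eq:weyl} and the bound for $\cL_\phi$, replacing $h_T$ by $h^\circ$ changes
\[
\sum_\phi h_T(\xi_\phi)\cL_\phi^{-\iota}b(\phi)
\]
by $O(\cM T^{-c})$, provided that $b(\phi)\ll(T+|\xi_\phi|)^{o(1)}$. Let $\E^\circ$ be the average formed with $h^\circ$.

If $\iota=1$, put $A(\pi)=1$. If $\iota=0$, fix a smooth $V_0\ge0$ supported in $[1/2,2]$ with integral $1$, and put
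\[
A(\pi)=T^{-\eps}\sum_\ell\lambda_{\pi\times\tilde\pi}(\ell)\,V_0(\ell/T^\eps)\ge0,
\]
where $\lambda_{\pi\times\tilde\pi}$ are the Dirichlet coefficients of $L(s,\pi\times\tilde\pi)$. For a regular cusp form, the Lindel\"of bound gives $A(\phi)=\cL_\phi+O(T^{-\eps/3})$. So in both cases
\[
\cL_\phi^{-\iota}=\big(A(\phi)+O(T^{-c})\big)/\cL_\phi.
\]
The function $A$ is $\preceq1$. It is a combination of functions $s_{\bl'}$ with $\|\bl'\|\preceq1$, and its coefficients have total size $\preceq1$. By Lemma \ref{lem:nu}(a), the number $A_0=\int A\,d\nu_J=\int A\,d\mu_{ST}$ is the same for all good $J$. By Proposition \ref{prop:eis}, $A_0\ge T^{-o(1)}$.

\begin{lemma}\label{lem:avg}
Let $b(\pi)\ll T^{O(1)}$, and suppose that $b(\phi)\ll T^{o(1)}$ for regular cusp forms. Then
\begin{equation}\label{eq:avg}
\E^\circ b=\operatorname*{Av}_J\ \frac1{A_0}\int_{\mathrm{cusp}}A\,b\,d\nu_J+O(T^{-c}),
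\end{equation}
where $\operatorname{Av}$ is the mean over good $J$ with respect to $h^\circ(\xi(J))\,d\omega(J)$. If $b\ll T^{o(1)}$ on all regular representations, then the integral may be extended over the whole spectrum.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:res}(a),(b) and \eqref{eq:weyl},
\[
\sum_\phi\frac{h^\circ(\xi_\phi)b(\phi)}{\cL_\phi^\iota}=\int_{\mathrm{good}}\int_{\mathrm{cusp}}h^\circ(\xi_\phi)A(\phi)b(\phi)\,d\nu_J(\phi)\,d\omega(J)+O(\cM T^{-c}).
\]
By Lemmas \ref{lem:nu}(b) and \ref{lem:res}(c), replacing $h^\circ(\xi_\phi)$ by $h^\circ(\xi(J))$ costs $\preceq\cM T^{1/2}/M\ll\cM T^{-c}$. Lemma \ref{lem:res}(c) also gives $\int_{\mathrm{good}}h^\circ(\xi(J))\,d\omega\asymp\cM$. Proposition \ref{prop:eis} yields the last assertion of the lemma. Taking $b=1$ then evaluates the denominator of $\E^\circ$.
\end{proof}

In particular, the denominator of $\E$ is at least $\cM T^{-o(1)}$. So $\E b=\E^\circ b+O(T^{-c})$ whenever $b(\phi)\ll(T+|\xi_\phi|)^{o(1)}$.

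The proof of the lemma also applies with $h^\circ(\xi)\log|\xi_j/T|$ or $h^\circ(\xi)\log|(\xi_i-\xi_j)/T|$ in place of $h^\circ$. These logarithms are locally integrable, so
\begin{equation}\label{eq:cond}
\E^\circ\log|\xi_j|=\log T+O(1),\qquad\E^\circ\log|\xi_i-\xi_j|=\log T+O(1).
\end{equation}

\subsection{Completion of the proof}
Let $b(\pi)$ be the sum over $\ell$ in Theorem \ref{thm:primes}. By Lemmas \ref{lem:grh} and \ref{lem:avg}, it suffices to show that $\int Ab\,d\nu_J\ll T^{-c}$ for good $J$, with $c$ independent of $\eps$. We may assume $\delta<1/(4n)$.

The terms $\ell=p^j$ with $j>n$ contribute $\preceq Y^{-c}$ by Lemma \ref{lem:grh}, whose constant $c$ depends only on $n$. For $j\le n$, expand $a_\pi(p^j)$ by \eqref{eq:hook}. The only hook with $n$ parts is $(1^n)$. Its Schur polynomial equals $1$ on $\pi$, so it contributes $\preceq Y^{1/n-1/2}$.

The other terms form a sum $\cP$ as in \S\ref{sec:bounds}, with $X=Y$. Condition \eqref{eq:pcond} holds because $p\gg Y^{1/n}$. Since $s_{(1^n)}$ vanishes on $\GL(m)$ for $m<n$, formula \eqref{eq:hook} gives
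\[
\cP^*(\sigma)=\sum_{\ell=p^j,\ j\le n}\frac{\Lambda(\ell)a_\sigma(\ell)}{\sqrt\ell}\Big(\frac Y\ell\Big)^{1/2}V\Big(\frac\ell Y\Big).
\]
For dual $\sigma$ this is $O(\log^2T)$, by \eqref{eq:large} and both parts of Lemma \ref{lem:grh}. Proposition \ref{prop:key} now gives $\int A\cP\,d\nu_J\preceq T^{-\delta/(2n)}$. \qed

\section{The Explicit Formula and Proof of Theorem \ref{thm:main}}\label{sec:expl}

We may take $\psi$ real. Counting zeros gives $D(\phi;\psi)\ll\log(T+|\xi_\phi|)$, so we may replace $\E$ by $\E^\circ$. For regular $\phi$, the explicit formula \cite[\S5.5]{IK} and Stirling's formula give
\begin{equation}\label{eq:expl}
D(\phi;\psi)=\frac{\hat\psi(0)}{\log C_\rho}\sum_j\log|\xi_j|-\frac2{\log C_\rho}\operatorname{Re}\sum_\ell\frac{\Lambda(\ell)a_\phi(\ell)}{\sqrt\ell}\hat\psi\Big(\frac{\log\ell}{\log C_\rho}\Big)+O\Big(\frac1{\log T}\Big).
\end{equation}
By \eqref{eq:cond}, the first term has mean $\hat\psi(0)+O(1/\log T)$.

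Split the sum over $\ell$ smoothly into dyadic blocks $\ell\asymp Y$. By the support of $\hat\psi$, we have $Y\le T^{n^2-1-\delta}$ for some $\delta>0$. The blocks with $Y\ge T^{1/2}$ have total mean $O(T^{-c})$, by Theorem \ref{thm:primes}.

For the other blocks use Lemmas \ref{lem:grh}, \ref{lem:avg} and \ref{lem:nu}(a). Up to a total error $O(T^{-c})$, they allow us to replace $a_\phi(p^j)$ by
\[
A_0^{-1}\int A(\pi)\,a_\pi(p^j)\,d\mu_{ST}.
\]
This is at most $n$ in absolute value. It vanishes unless $n\mid j$, because $A$ is unchanged when the Satake parameters at $p$ are multiplied by an $n$th root of unity. As $n\ge3$, the resulting sum over prime powers is $O(1)$. \qed

\section{Proof of Theorem \ref{thm:gl3}}\label{sec:gl3}

Now $n=3$ and $A=1$. We have
\[
L(s,\sym^2\pi)=\frac{L(s,\pi\times\pi)}{L(s,\tilde\pi)},\qquad L(s,\Ad\pi)=\frac{L(s,\pi\times\tilde\pi)}{\zeta(s)}.
\]
The explicit formulas follow from these identities, any pole on the critical line being counted as a zero of negative multiplicity. As before we pass to $\E^\circ$. Regular forms are not self-dual, so \eqref{eq:expl} holds with $a_\phi(p^j)$ replaced by $\tr\rho(\alpha^j)$, where $\alpha$ is the Satake class at $p$. The numbers $\xi_j$ are replaced by the six nonzero weights of $\rho$ evaluated at $\xi$. Up to sign and a factor $2$, each of these is some $\xi_j$ or $\xi_i-\xi_j$. So by \eqref{eq:cond} the first term again has mean $\hat\psi(0)+O(1/\log T)$.

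By the Ramanujan conjecture, the terms with $j\ge3$ contribute $O(1/\log T)$. For small $\delta>0$, the remaining terms satisfy $p^j\le T^{15/4-\delta}$ for $\sym^2$ and $p^j\le T^{8/3-\delta}$ for $\Ad$.

\subsection{Local analysis}
The characters that occur are
\begin{align*}
\tr\sym^2(\alpha)&=s_{(2)},&\tr\sym^2(\alpha^2)&=s_{(4)}-s_{(3,1)}+s_{(2,2)},\\
\tr\Ad(\alpha)&=s_{(2,1)},&\tr\Ad(\alpha^2)&=1+s_{(4,2)}-s_{(3)}-s_{(3,3)}.
\end{align*}
By the prime number theorem, the constant $1$ in the last identity contributes
\[
-\frac2{\log C_\rho}\sum_p\frac{\log p}p\,\hat\psi\Big(\frac{2\log p}{\log C_\rho}\Big)=-\frac12\psi(0)+O\Big(\frac1{\log T}\Big).
\]
This accounts for the symplectic density. It remains to show that each dyadic block $p^j\asymp Y$ of each other Schur polynomial has mean $O(T^{-c})$. We first prove this for the integral against $\nu_J$ over the whole spectrum. For $Y\le T^{1/2}$, that integral vanishes by Lemma \ref{lem:nu}(a). So let $Y\ge T^{1/2}$.

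\subsection{Squares of primes}
Here $X=Y^{|\lambda|/2}\le T^{8-\delta}$. Condition \eqref{eq:pcond} holds, since $p\ll T^{15/8}$ and $|\lambda|=4$ for $\sym^2$, while $p\ll T^{4/3}$ and $|\lambda|\le6$ for $\Ad$. The Ramanujan conjecture gives $\cP^*\ll1$. So Proposition \ref{prop:key} applies.

\subsection{Primes}
Take $X=Y^2\le T^{15/2-\delta}$ for $\sym^2$, and $X=Y^3\le T^{8-\delta}$ for $\Ad$. We must bound $\cP^*(\sigma)$ for dual $\sigma$. For $m=1$, $\cP^*$ is either a sum over primes for the character $\sigma^2$ or zero, and \eqref{eq:large} suffices.

Let $m=2$. Write $\mu_1,\mu_2$ for the parameters of $\sigma$, and $\omega_\sigma$ for its central character. The relevant $L$-functions are
\[
L(s,\sigma\times\sigma)/L(s,\omega_\sigma)\qquad\text{and}\qquad L(s,\sigma\otimes\omega_\sigma).
\]
Their poles and zeros on the line $\operatorname{Re}s=1$ lie among the points $1-\mu_i-\mu_j$ in the first case, and among $1-2\mu_1-\mu_2$ and $1-\mu_1-2\mu_2$ in the second. If these points have height at least $T^{1/2}$, then GRH gives $\cP^*\ll\log T$. The points $1-2\mu_j$ are covered by \eqref{eq:large}. For the others we compare coefficients in \eqref{eq:dual}.

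Suppose that $\theta$ is not constant. Let $l$ be the index where it takes its minority sign, and let $i,j$ be the other two indices. Then $I_\theta(x)$ is proportional to $x^2+\xi_lx+\frac12\xi_i\xi_j-\xi_l^2$. Hence $\mu_1,\mu_2\preceq T$, and
\begin{align*}
\mu_1+\mu_2&=-i\xi_l+O(T^{1/2+C\eps}),\\
(2\mu_1+\mu_2)(\mu_1+2\mu_2)&=-\xi_l^2-\tfrac12\xi_i\xi_j+O(T^{3/2+C\eps}).
\end{align*}
By the definition of $\cD$, all three linear forms are $\approx T$.

Suppose that $\theta$ is constant. Then
\[
T^{5/2}\preceq|\Xi|\preceq X^{1/3},\qquad\mu_1+\mu_2\preceq|\Xi|T^{-3/2},\qquad|\mu_1\mu_2|\asymp|\Xi|.
\]
For $\sym^2$ the first condition is impossible. For $\Ad$ we have $|\Xi|\preceq T^{8/3}$, so $|\mu_1+\mu_2|^2\preceq|\Xi|T^{-1/3}$. Therefore $\mu_1$, $\mu_2$, $2\mu_1+\mu_2$ and $\mu_1+2\mu_2$ all have size $\asymp|\Xi|^{1/2}\ge T$.

Thus Proposition \ref{prop:key} applies in all cases.

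\subsection{Removing the continuous spectrum}
Let $\pi$ be regular. A block of squares of primes is $O(1)$. A block of primes for $\sym^2$ is $O(\log T)$, because the poles at $1-\mu_i-\mu_j$ have height $\approx T$. Lemma \ref{lem:avg} therefore applies to these blocks with the integral over the whole spectrum.

A block of primes for $\Ad$, with weight $V(p/Y)$, equals
\begin{equation}\label{eq:polar}
(r(\pi)-1)\,\widetilde V(1/2)\,Y^{1/2}+O(\log T).
\end{equation}
First use this with a nonzero $V\ge0$ and $Y_0=T^{(8-\delta)/3}$. The argument above applies to this block too, and shows that its integral against $\nu_J$ is $O(1)$. Hence
\[
\int(r(\pi)-1)\,d\nu_J\ll Y_0^{-1/2}\log T.
\]
For the blocks in the explicit formula we have $Y\ll T^{8/3-\delta}=Y_0T^{-2\delta/3}$. By \eqref{eq:polar}, the continuous spectrum contributes $O(T^{-\delta/4})$ to each of them. So their integrals over the cuspidal spectrum are $O(T^{-c})$, and \eqref{eq:avg} completes the proof. \qed

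\begin{thebibliography}{JPSS}

\bibitem[BCL]{BCL} S. Baluyot, V. Chandee and X. Li, \emph{Low-lying zeros of a large orthogonal family of automorphic $L$-functions}, arXiv:2310.07606.

\bibitem[Bl]{Bl} V. Blomer, \emph{Applications of the Kuznetsov formula on $\GL(3)$}, Invent. Math. 194 (2013).

\bibitem[BBR]{BBR} V. Blomer, J. Buttcane and N. Raulf, \emph{A Sato--Tate law for $\GL(3)$}, Comment. Math. Helv. 89 (2014).

\bibitem[Bu]{Bu} J. Buttcane, \emph{The arithmetic Kuznetsov formula on $\GL(3)$, II: The general case}, arXiv:1909.09232.

\bibitem[BZ]{BZ} J. Buttcane and F. Zhou, \emph{Plancherel distribution of Satake parameters of Maass cusp forms on $\GL_3$}, arXiv:1611.01253.

\bibitem[DE]{DE} I. Dumitriu and A. Edelman, \emph{Matrix models for beta ensembles}, J. Math. Phys. 43 (2002).

\bibitem[FL]{FL} T. Finis and E. Lapid, \emph{On the remainder term of the Weyl law for congruence subgroups of Chevalley groups}, arXiv:1908.06626.

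\bibitem[Fr]{Fr} S. Friedberg, \emph{Poincar\'e series for $\GL(n)$: Fourier expansion, Kloosterman sums, and algebreo-geometric estimates}, Math. Z. 196 (1987).

\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[GK]{GK} D. Goldfeld and A. Kontorovich, \emph{On the $\GL(3)$ Kuznetsov formula with applications to symmetry types of families of $L$-functions}, arXiv:1203.6667.

\bibitem[Gr]{Gr} D. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv. 59 (1984).

\bibitem[HU]{HU} R. Howe and T. Umeda, \emph{The Capelli identity, the double commutant theorem, and multiplicity-free actions}, Math. Ann. 290 (1991).

\bibitem[HR]{HR} C. Hughes and Z. Rudnick, \emph{Linear statistics of low-lying zeros of $L$-functions}, Q. J. Math. 54 (2003).

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

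\bibitem[ILS]{ILS} H. Iwaniec, W. Luo and P. Sarnak, \emph{Low lying zeros of families of $L$-functions}, Publ. Math. IH\'ES 91 (2000).

\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations I}, Amer. J. Math. 103 (1981).

\bibitem[Ja]{Ja} S. Jana, \emph{Applications of analytic newvectors for $\GL(n)$}, arXiv:2001.09640.

\bibitem[KS]{KS} N. Katz and P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, Amer. Math. Soc., 1999.

\bibitem[Ko]{Ko} B. Kostant, \emph{Quantization and representation theory}, in: Representation theory of Lie groups, London Math. Soc. Lecture Note Ser. 34, 1979.

\bibitem[LM]{LM} E. Lapid and W. M\"uller, \emph{Spectral asymptotics for arithmetic quotients of $\mathrm{SL}(n,\R)/\mathrm{SO}(n)$}, Duke Math. J. 149 (2009).

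\bibitem[LRS]{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66, Part 2, 1999.

\bibitem[MT]{MT} J. Matz and N. Templier, \emph{Sato--Tate equidistribution for families of Hecke--Maass forms on $\mathrm{SL}(n,\R)/\mathrm{SO}(n)$}, Algebra Number Theory 15 (2021).

\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem[NV]{NV} P. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).

\bibitem[Pa]{Pa} A. Paul, \emph{One-level density of zeros of $\Gamma_1(q)$ $L$-functions}, arXiv:2512.20066.

\bibitem[Sh]{Sh} T. Shintani, \emph{On an explicit formula for class-1 ``Whittaker functions'' on $\GL_n$ over $P$-adic fields}, Proc. Japan Acad. 52 (1976).

\bibitem[St]{St} E. Stade, \emph{Archimedean $L$-factors on $\GL(n)\times\GL(n)$ and generalized Barnes integrals}, Israel J. Math. 127 (2002).

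\end{thebibliography}

\end{document}
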